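\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Nb}{\mathbf{N}}
\newcommand{\Bb}{\mathbf{B}}
\newcommand{\ff}{\mathfrak{f}}

\title{Particle Systems on Arbitrary Networks}
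\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine when interacting diffusions on a sequence of networks converge, and we identify all possible limits. The interaction matrices are only assumed to be substochastic, so dense parts, sparse parts and hubs may coexist. The empirical measures converge for all Lipschitz coefficients if and only if certain homomorphism densities of the matrices converge, and this always happens along a subsequence. Every limit is a McKean--Vlasov system of kernel-weighted conditional laws in which each agent has its own common noise, generated by the network. We deduce necessary and sufficient conditions for the law of large numbers and for the classical mean-field limit.
\end{abstract}

\tableofcontents

\section{Introduction}

We consider $n$ diffusions placed on the vertices of a weighted directed network. Particle $i$ is driven by a private Brownian motion and by one shared with all the others, and its coefficients depend on the measure $\sum_j\xi_{ij}\delta_{X_j(t)}$. We require only that the matrix $\xi$ has nonnegative entries and row sums at most one. This covers every graph scaled by $1/n$ and every graph normalized by its degrees, however inhomogeneous. The problem is to decide for which sequences of matrices the empirical measure converges, and to describe the limit.

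Two theories address this problem. The first applies when all individual weights are small. It leads to the McKean--Vlasov equation \cite{Szn,DGL}, to graphon systems \cite{BCW,CDP,BHK}, and to equations on more singular kernels \cite{KX,JPS}. Its most general compactness theorem, due to Jabin, Poyato and Soler \cite{JPS}, assumes bounded row sums, bounded column sums and $\max_{i,j}|\xi_{ij}|\to0$. The second theory applies when the graphs converge locally to a locally finite graph \cite{BS}. The limit is then a countable system of stochastic differential equations \cite{ORS,LRW}. Models with finitely many major agents \cite{CZ} belong to neither theory.

Lacker and Soret \cite[Section 1]{LS}, writing about games, single out two questions: for which graph sequences is the mean-field approximation valid, and what is the limit model for a general sequence? A common description of dense, sparse and intermediate networks is also the aim of Kuehn's program on graphops \cite{Kue}; see \cite{CH} for a recent proposal for games. To our knowledge, both questions have remained open even for uncontrolled diffusions. Very simple graphs, such as the complete graph with every edge subdivided, fall outside all the results above.

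This paper answers both questions for diffusions with substochastic interaction matrices. Theorem \ref{thm:main} gives a necessary and sufficient condition for convergence, stated in terms of the matrices alone, and shows that it holds along a subsequence of any sequence. The possible limits are exactly the systems \eqref{eq:limit}, indexed by substochastic Borel kernels. We then characterize the sequences that satisfy a law of large numbers (Theorem \ref{thm:lln}) and those with a McKean--Vlasov limit (Corollary \ref{cor:regimes}). For degree-normalized undirected graphs, the latter holds if and only if the degree of a uniformly chosen vertex diverges. The convergence criterion remains valid for bounded Borel pair interactions with additive noise (Theorem \ref{thm:borel}).

Our starting point is the approach of Bayraktar, He and Kim \cite{BHK} to graphon systems with common noise. They express the interaction as an unnormalized weighted average of conditional laws, and they use conditional independence to identify limits through joint moments. On a general network, conditioning on the external noise does not make the neighbors of an agent independent, because they may listen to the same vertices. We show that this dependence is itself a common noise. It is carried by a countable set that depends on the agent, namely the atoms of the iterated kernel. After conditioning on the noises of this set, the method of \cite{BHK} applies with estimates that are uniform over all networks.

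Several other ingredients have precedents. Tree densities govern the limit in \cite{JPS}. Our densities also record coincidences between vertices of a tree, and they are a rooted variant of Male's traffic distributions \cite{Male}. Kernels and operators serve as graph limits in \cite{KLS,BSz}, for other topologies. We construct the limit kernel on the space of iterated measures of \cite{MZ,GR}, separating vertices by random labels as for Bernoulli graphings \cite{Lov}. Random initial states are used for a similar purpose in graph neural networks \cite{ACGL}. The extension to Borel interactions uses the entropy hierarchy of \cite{Lac,LYZ}.

We work on a finite time horizon. Signed weights, which \cite{JPS} allows, and unbounded row sums are not treated.

\section{Setting}

\subsection{Finite particle system and limiting particle system}

Fix $T>0$ and a compact metric space $\Theta$ of marks. Let $\Cc^d=C([0,T],\R^d)$ and $\|x\|_t=\sup_{s\le t}|x(s)|$.

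\begin{defn}
A \emph{network} is a tuple $\Nb=(S,\nu,K,\theta)$, where $S$ is a standard Borel space, $\nu$ is a probability measure on $S$, $K$ is a Borel kernel on $S$ with $K(u,S)\le1$, and $\theta:S\to\Theta$ is Borel. It is \emph{finite} if $S$ is finite. We then write $S=[n]$, $\nu_i=\nu(\{i\})$ and $\xi_{ij}=K(i,\{j\})$.
\end{defn}

Let $W$ be a $d_0$-dimensional Brownian motion. Independently of $W$, let $Z_u=(U_u,B_u)$, $u\in S$, be independent pairs, each made of a uniform variable on $[0,1]$ and an independent $d$-dimensional Brownian motion. We use the completed filtration generated by these processes, with all $U_u$ known at time zero. The drift, private diffusion and common diffusion coefficients form the matrix $\phi=(\phi_p,\phi_b,\phi_w)$, and we abbreviate
\[
\phi\,d\Bb_u=\phi_p\,dt+\phi_b\,dB_u+\phi_w\,dW .
\]
On a finite network, the particle system and its empirical measure are
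\begin{equation}\label{eq:finite}
\begin{gathered}
dX_i(t)=\phi\Big(\theta(i),X_i(t),\sum_j\xi_{ij}\delta_{X_j(t)}\Big)d\Bb_i(t),\qquad X_i(0)=\phi_0(\theta(i),U_i),\\
\mu^{\Nb}=\sum_i\nu_i\delta_{X_i}.
\end{gathered}
\end{equation}
The main case is $\nu_i=1/n$. The marks allow the coefficients and the initial positions to be correlated with the network in any way.

On a general network, define the \emph{hubs} of a subprobability measure $\lambda$ on $S$ by
\[
H(\lambda)=\{a\in S:\ \lambda K^k(\{a\})>0\text{ for some }k\ge0\}.
\]
This set is countable. Put $H_u=H(K(u,\cdot))$ and $\bar H_u=H(\delta_u)=\{u\}\cup H_u$. For countable $A\subset S$, let $\Gc_A=\sigma(W,Z_a:a\in A)$. The particle system on $\Nb$ is
\begin{equation}\label{eq:limit}
\begin{gathered}
dX_u(t)=\phi\Big(\theta(u),X_u(t),\int_SK(u,dv)\,\Lc\big(X_v(t)\,\big|\,\Gc_{H_u}\big)\Big)d\Bb_u(t),\\
X_u(0)=\phi_0(\theta(u),U_u),\qquad
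\mu^{\Nb}=\int_S\nu(du)\,\Lc\big(X_u\,\big|\,\Gc_{H(\nu)}\big).
\end{gathered}
\end{equation}
We look for solutions such that $X_u$ is $\Gc_{\bar H_u}$-measurable.

On a finite network, $\xi_{ij}>0$ implies $\bar H_j\subset H_i$, and $\nu_j>0$ implies $\bar H_j\subset H(\nu)$. The conditional laws are then Dirac masses, and \eqref{eq:limit} is \eqref{eq:finite}. If $\nu$ is Lebesgue measure on $[0,1]$ and $K(u,dv)=G(u,v)dv$ for a graphon $G$, then $H_u=H(\nu)=\emptyset$, and \eqref{eq:limit} is the system of \cite{BHK}.

\subsection{Distances between positive measures}

Let $\Mc$ be the set of measures $\mu$ on $\R^d$ with mass $m_\mu\le1$ and finite second moment. When $m_\mu=m_{\mu'}$, let $\Wc_2^2(\mu,\mu')$ be the infimum of $\int|x-y|^2d\pi$ over the measures $\pi$ with marginals $\mu,\mu'$.

To compare different masses, we add an isolated cemetery point $\dagger$. For a subprobability measure on any space, write $\hat\mu=\mu+(1-m_\mu)\delta_\dagger$. Embed $\R^d\cup\{\dagger\}$ in $\R^{d+1}$ by $x\mapsto(x,0)$ and $\dagger\mapsto(0,1)$, and equip $\Mc$ with the metric
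\[
D(\mu,\mu')=\Wc_2(\hat\mu,\hat\mu').
\]
Convergence in $D$ is weak convergence together with convergence of second moments. The sets $\{\mu\in\Mc:\int|x|^6d\mu\le R\}$ are compact.

\subsection{Borel fields of processes}\label{sec:fields}

The family $(Z_u)$ is not jointly measurable in $u$ and the sample point. The following notion makes such measurability unnecessary.

The set $\{(u,a):a\in\bar H_u\}$ is Borel and has countable nonempty sections. By the Lusin--Novikov theorem \cite[Theorem 18.10]{Kec}, it is a countable union of graphs of Borel maps $h_j:S\to S$. We may take $h_1(u)=u$.

\begin{defn}
A \emph{field} is a family $Y=(Y_u)_{u\in S}$ of continuous adapted processes such that $\sup_u\E\|Y_u\|_T^2<\infty$ and, for some Borel map $\Psi$,
\begin{equation}\label{eq:field}
Y_u=\Psi\big(u,W,(Z_{h_j(u)})_{j\ge1}\big)\quad\text{a.s., for every }u\in S.
\end{equation}
\end{defn}

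Two enumerations $(h_j)$ are Borel reindexings of each other, so the choice does not matter. For countable $A$ we use the following version of $\Lc(Y_v|\Gc_A)$. In \eqref{eq:field}, keep $W$ and the noises $Z_{h_j(v)}$ with $h_j(v)\in A$, and integrate out the others, with one integration variable for each distinct point. This version is jointly measurable in $v$ and the sample point. We may therefore define the random measure on path space
\[
M^\lambda[Y]=\int_S\lambda(dv)\,\Lc(Y_v\,|\,\Gc_{H(\lambda)}),
\]
whose time marginals are denoted by $M^\lambda_t[Y]$. By Fubini's theorem, another choice of $\Psi$ changes it only on a null set.

We shall also evaluate fields at countably many random points $V$ of $S$. Expectations are then taken first over the noise, with $V$ fixed, and afterwards over $V$. The joint law of the noises at a sequence of points depends only on which of the points coincide. Hence the inner expectations are Borel in $V$, and the iterated integral defines a joint law.

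\subsection{Pattern densities}

Let $\T$ be the set of nonempty finite words over $\N$. The one-letter words are the roots, and the children of $\alpha$ are $\alpha1,\alpha2,\dots$. The \emph{branching walk} $(V_\alpha)_{\alpha\in\T}$ of a network is generated as follows. The values at the roots are independent with law $\nu$. Given the previous generations, the values $V_{\alpha j}$ are independent with laws $\hat K(V_\alpha,\cdot)$, and $\dagger$ is absorbing. A word $\alpha$ is \emph{alive} if $V_\alpha\ne\dagger$. We set $\theta(\dagger)=\dagger$ and extend functions on $\Theta$ by zero at $\dagger$.

\begin{defn}
A \emph{forest} is a finite nonempty set $\ff\subset\T$ closed under taking parents. A \emph{pattern} $F$ consists of a forest $\ff$, a partition $\Pi$ of $\ff$, and functions $f_\alpha\in C(\Theta)$ for $\alpha\in\ff$. Its \emph{density} in $\Nb$ is
\[
t(F,\Nb)=\E\Big[\prod_{\alpha\in\ff}f_\alpha(\theta(V_\alpha))\ \mathbf 1\{V\text{ is constant on each block of }\Pi\}\Big].
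\]
We write $\Nb_n\to\Nb$ if $t(F,\Nb_n)\to t(F,\Nb)$ for all patterns $F$.
\end{defn}

For a finite network this is a weighted homomorphism count of the directed multigraph $\ff/\Pi$:
\begin{equation}\label{eq:hom}
t(F,\Nb)=\sum_{\substack{v:\ff\to[n]\\ \text{constant on blocks}}}\ \prod_{\text{roots }\rho\in\ff}\nu_{v(\rho)}\prod_{\alpha j\in\ff}\xi_{v(\alpha)v(\alpha j)}\prod_{\alpha\in\ff}f_\alpha(\theta(v(\alpha))).
\end{equation}
Examples are $\sum_{i,j}\nu_i\xi_{ij}$, $\sum_{i,j}\nu_i\xi_{ij}^2$ and $\sum_i\nu_i(\xi^k)_{ii}$.

\subsection{Notations and assumptions}

We write $\langle f,\mu\rangle=\int f\,d\mu$. The space $\Pc_2(\Cc^d)$ of probability measures with finite second moment carries the metric $\Wc_2$. Constants $C$ may depend on $T$ and on the coefficients, but never on the network.

\begin{assumption}\label{ass}
The coefficients are \emph{admissible}, in the following sense.
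\begin{enumerate}
\item The map $\phi_0:\Theta\times[0,1]\to\R^d$ is Borel and continuous in its first argument, and $\int_0^1\sup_\theta|\phi_0(\theta,z)|^6dz<\infty$.
\item The map $\phi$ is continuous on $\Theta\times\R^d\times\Mc$, and there is $L$ such that
\[
|\phi(\theta,x,\mu)-\phi(\theta,x',\mu')|\le L\big(|x-x'|+\Wc_2(\mu,\mu')\big)\quad\text{whenever }m_\mu=m_{\mu'}.
\]
\end{enumerate}
\end{assumption}

Comparing $(x,\mu)$ with $(0,m_\mu\delta_0)$ gives
\begin{equation}\label{eq:growth}
|\phi(\theta,x,\mu)|^2\le C\big(1+|x|^2+\langle|\cdot|^2,\mu\rangle\big).
\end{equation}
Admissible coefficients are called \emph{elementary} if $\phi_0$ is bounded, $\phi_b=I$, $\phi_w=0$, and $\phi_p(\theta,x,\mu)=\langle b,\mu\rangle$ with $b\in C_c^\infty(\R^d,\R^d)$. Statements about all admissible or all elementary coefficients include all dimensions $d$.

\begin{rem}
Condition (ii) holds for $\int b(x,y)\mu(dy)$ when $b$ is bounded and Lipschitz. It also holds for functions on $\R^d\times\Mc$ that are Lipschitz for the metric $\mathcal{WOP}_2$ of \cite{LLLT}, which is used in \cite{BHK}. Indeed, $\mathcal{WOP}_2^2=m_\mu\Wc_2^2$ for equal masses, and convergence in $D$ implies convergence in $\mathcal{WOP}_2$.
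\end{rem}

\section{Results}

We now state the results. The proofs not given here are in the appendices.

\subsection{Preliminaries}

Part (iii) of the first lemma explains the choice of conditioning in \eqref{eq:limit}.

\begin{lem}\label{lem:agg}
Let $Y,Y'$ be fields and let $\lambda$ be a subprobability measure on $S$.
\begin{enumerate}
\item The process $M^\lambda_t[Y]$ is adapted and continuous in $\Mc$, and its mass is $\lambda(S)$. The family $M^{K(u,\cdot)}[Y]$, $u\in S$, has a representation of the form \eqref{eq:field}.
\item $\E\,\Wc_2^2(M^\lambda_t[Y],M^\lambda_t[Y'])\le\int\lambda(dv)\,\E|Y_v(t)-Y'_v(t)|^2$.
\item Let $V_1,\dots,V_m$ be independent with law $\hat\lambda$, and set $Y_\dagger=\dagger$. Given $\Gc_{H(\lambda)}$, the variables $Y_{V_1},\dots,Y_{V_m}$ are independent with law $\hat M^\lambda[Y]$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:wp}
Under Assumption \ref{ass}, for every network there is a field $X$ solving \eqref{eq:limit}. Two such fields agree almost surely at each $u$. Moreover,
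\begin{equation}\label{eq:mom}
\sup_u\E\|X_u\|_T^6\le C,\qquad\sup_u\E|X_u(t)-X_u(s)|^4\le C|t-s|^2 .
\end{equation}
\end{lem}

We also use the following consequence of \cite[Theorem 1]{FG}, taken with $p=2$ and $q=6$.

\begin{lem}\label{lem:fg}
If $\kappa^m$ is the empirical measure of $m$ independent samples from a probability measure $\kappa$ on $\R^{d+1}$, then
$\E\,\Wc_2^2(\kappa^m,\kappa)\le C_d\langle|\cdot|^6,\kappa\rangle^{1/3}m^{-2/(d+4)}$.
\end{lem}

\subsection{Convergence of networks}

Write $\alpha\sim\beta$ if $V_\alpha=V_\beta\ne\dagger$. The \emph{sample} of a network is the random pair $(\sim,(\theta(V_\alpha))_{\alpha\in\T})$. It takes values in the set $\Sigma$ of pairs $(\sim,(\theta_\alpha))$ such that children of words marked $\dagger$ are marked $\dagger$, and $\sim$ is an equivalence relation on the remaining words. This set is closed in $\{0,1\}^{\T\times\T}\times(\Theta\cup\{\dagger\})^\T$, hence compact and metrizable.

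\begin{lem}\label{lem:sample}
We have $\Nb_n\to\Nb$ if and only if the sample of $\Nb_n$ converges in law to the sample of $\Nb$.
\end{lem}

\begin{proof}
The continuous functions $\mathbf 1\{\alpha\sim\beta\}$ and $f(\theta_\alpha)$, $f\in C(\Theta)$, separate the points of $\Sigma$. By the Stone--Weierstrass theorem, their finite products and the constants span a dense subspace of $C(\Sigma)$. Such a product vanishes unless all words appearing in it, and their ancestors, are alive. Its expectation is therefore a pattern density, for the partition generated by the pairs that appear. Every pattern density arises in this way.
\end{proof}

\begin{thm}\label{thm:compact}
\leavevmode
\begin{enumerate}
\item Every sequence of networks has a subsequence that converges to a network.
\item Every network is a limit of finite networks.
\end{enumerate}
\end{thm}

In (ii), the weights $\nu_i$ of the finite networks need not be uniform. The proof, in Appendix \ref{app:limits}, does not involve the dynamics.

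\subsection{Convergence of particle systems}

\begin{prop}\label{prop:cont}
Under Assumption \ref{ass}, if $\Nb_n\to\Nb=(S,\nu,K,\theta)$, then
\begin{equation}\label{eq:conv}
(W,\mu^{\Nb_n})\longrightarrow(W,\mu^{\Nb})\quad\text{in law in }\Cc^{d_0}\times\Pc_2(\Cc^d).
\end{equation}
If also $H(\nu)=\emptyset$ and all systems use the same $W$, then $\E\,\Wc_2^2(\mu^{\Nb_n},\mu^{\Nb})\to0$.
\end{prop}

The main theorem shows that no other limit occurs and that no weaker condition on the networks suffices.

\begin{thm}\label{thm:main}
For any sequence of networks $\Nb_n$, the following are equivalent.
\begin{enumerate}
\item The density $t(F,\Nb_n)$ converges for every pattern $F$.
\item There is a network $\Nb$ such that \eqref{eq:conv} holds for all admissible coefficients.
\item The measures $\mu^{\Nb_n}$ converge in law for all elementary coefficients.
\end{enumerate}
A network $\Nb$ has the property in (ii) if and only if $\Nb_n\to\Nb$. Every sequence of networks has a subsequence satisfying (i)--(iii).
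\end{thm}

In general the limit is random even given $W$. The next result says exactly when it is not.

\begin{thm}\label{thm:lln}
Let $\Nb_n$ be finite networks with weights $\nu^n$ and matrices $\xi^n$. Then
\begin{equation}\label{eq:lln}
\E\,\Wc_2^2\big(\mu^{\Nb_n},\E[\mu^{\Nb_n}|W]\big)\longrightarrow0
\end{equation}
for all admissible coefficients if and only if
\begin{equation}\label{eq:wise}
\max_j\big(\nu^n(\xi^n)^k\big)_j\longrightarrow0\quad\text{for every }k\ge0 .
\end{equation}
\end{thm}

For linear averaging in discrete time, \eqref{eq:wise} is the finite-time wisdom condition of \cite{BFF}.

\begin{cor}\label{cor:regimes}
Suppose that $\Theta$ is a point and that $\Nb_n$ has $n$ vertices, uniform weights $\nu^n$ and matrix $\xi^n$. Let $\mu^*$ be the conditional McKean--Vlasov law, that is, the measure in \eqref{eq:limit} when $\nu$ and all $K(u,\cdot)$ are Lebesgue measure on $[0,1]$.
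\begin{enumerate}
\item Let the matrices $\xi^n$ be stochastic. Then $\E\,\Wc_2^2(\mu^{\Nb_n},\mu^*)\to0$ for all admissible coefficients if and only if
\begin{equation}\label{eq:mv}
c_k^n:=\sum_i\big(\nu^n(\xi^n)^k\big)_i\sum_j(\xi^n_{ij})^2\longrightarrow0\quad\text{for every }k\ge0 .
\end{equation}
\item Let $\xi^n$ be the simple random walk matrix of a simple undirected graph $G_n$ without isolated vertices. Then \eqref{eq:mv} holds if and only if the degree of a uniform vertex tends to infinity in probability.
\item For matrices as in (ii), suppose that $(G_n)$ is relatively compact for local weak convergence of locally finite rooted graphs. Then the conditions of Theorem \ref{thm:main} hold if and only if $G_n$ converges locally weakly.
\item Let $\xi^n=G^n/n$, where $G^n$ is symmetric with entries in $[0,1]$. Then the conditions of Theorem \ref{thm:main} hold if and only if the homomorphism density of each finite tree in $G^n$ converges.
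\end{enumerate}
\end{cor}

\begin{rem}
Cut norm convergence implies convergence of tree densities \cite{Lov}. Proposition \ref{prop:cont} thus gives, under Assumption \ref{ass}, the law of large numbers of \cite{BHK} for the empirical measure. By Theorem \ref{thm:main}, two graphons give the same limit for all coefficients exactly when their tree densities agree. This is fractional isomorphism in the sense of \cite{GR}.
\end{rem}

\begin{example}
Insert a new vertex in each edge of the complete graph on $n$ vertices. Take uniform weights and the simple random walk matrix. Explore a fixed forest word by word. With probability $1-O(1/n)$, each root is an inserted vertex with two new endpoints, and each step from an original vertex leads to an inserted vertex whose other endpoint is new. The limit is therefore $S=[0,1]\sqcup[0,1]^2$, with $\nu$ Lebesgue measure on the square and
\[
K((x,y),\cdot)=\tfrac12(\delta_x+\delta_y),\qquad K(x,\cdot)=\int_0^1\delta_{(x,y)}\,dy .
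\]
Here $H(\nu)=\emptyset$, $H_{(x,y)}=\{x,y\}$ and $H_x=\{x\}$. The particles $X_{(x,y)}$ and $X_x$ interact, respectively, with
\[
\tfrac12\big(\delta_{X_x(t)}+\delta_{X_y(t)}\big)\qquad\text{and}\qquad\int_0^1\Lc\big(X_{(x,y)}(t)\,\big|\,W,Z_x\big)dy .
\]
Thus the private noise of $x$ returns to it as the common noise of its neighbors. Two children of a root coincide with probability $1/2$, which is impossible for a graphon. Two children of one of those children never coincide, which is impossible for a locally finite graph.
\end{example}

With additive noise, no regularity of a pair interaction is needed.

\begin{thm}\label{thm:borel}
Let $\Nb_n\to\Nb$, where the $\Nb_n$ are finite and $\xi^n_{ii}=0$. Let $b:\R^{2d}\to\R^d$ be bounded and Borel, and let $\phi_0$ satisfy Assumption \ref{ass} (i). Then the empirical measures $\sum_i\nu_i^n\delta_{X_i}$ of the weak solutions of
\[
dX_i(t)=\sum_j\xi^n_{ij}\,b(X_i(t),X_j(t))\,dt+dB_i(t),\qquad X_i(0)=\phi_0(\theta^n(i),U_i),
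\]
converge in law in $\Pc_2(\Cc^d)$. If $b_k$ are standard mollifications of $b$, the measures $\mu^{\Nb}$ associated with $b_k$ converge in law to the same limit as $k\to\infty$.
\end{thm}

\subsection{Convergence rates}

Proposition \ref{prop:cont} rests on an approximation by finite trees whose accuracy does not depend on the network. Fix $m\ge1$. For each living word $\alpha$, let $Y^0_\alpha$ be the constant process $\phi_0(\theta(V_\alpha),U_{V_\alpha})$. For $r\ge0$, let $Y^{r+1}_\alpha$ start from the same value and solve
\begin{equation}\label{eq:tree}
dY^{r+1}_\alpha(t)=\phi\Big(\theta(V_\alpha),Y^{r+1}_\alpha(t),\frac1m\sum_{j\le m,\ V_{\alpha j}\ne\dagger}\delta_{Y^r_{\alpha j}(t)}\Big)d\Bb_{V_\alpha}(t).
\end{equation}
Words at the same point of $S$ use the same noise. Given $V$, each $Y^r_\alpha$ is a component of a finite system with Lipschitz coefficients.

\begin{thm}\label{thm:rate}
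Under Assumption \ref{ass}, there are $C$ and $\varepsilon_m\to0$ such that, for every network, every $u\in S$ and all $m,r\ge1$,
\[
\E\big[\|Y^r_1-X_{V_1}\|_T^2\,\big|\,V_1=u\big]\le C\Big(\varepsilon_m+\frac{C^r}{r!}\Big).
\]
Here the conditioning means that the walk is started at $u$. If $\phi$ is uniformly Lipschitz in $\mu$ for the metric $D$, one can take $\varepsilon_m=m^{-2/(d+4)}$.
\end{thm}

\appendix

\section{Proofs}

\begin{proof}[Proof of Lemma \ref{lem:agg}]
(i) The measure $M^\lambda[Y]$ has mass $\lambda(S)$, and its second moment on path space has finite expectation. Its marginal flow is therefore a.s. continuous in $\Mc$.

The Brownian increments after time $t$ are independent of the past. Hence $\Lc(Y_v(t)|\Gc_{H(\lambda)})$ is a.s. unchanged if we condition only on the part of $\Gc_{H(\lambda)}$ generated up to time $t$. Integrating in $v$ gives adaptedness.

The condition $h_j(v)\in H_u$ is Borel in $(u,v)$. When it holds, the least $l$ with $h_l(u)=h_j(v)$ is also Borel in $(u,v)$. Our version of $\Lc(Y_v|\Gc_{H_u})$ is thus a Borel function of $(u,v,W,(Z_{h_l(u)})_l)$. Integration against $K(u,dv)$ gives the representation.

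(ii) The pair $(Y,Y')$ is a field with values in $\R^{2d}$, and $M^\lambda_t[(Y,Y')]$ is a coupling of the two measures. Its expected cost is the right-hand side.

(iii) If $a\notin H(\lambda)$, then $\int\lambda(dv')K^k(v',\{a\})=0$ for all $k\ge0$. Thus $a\notin\bar H_{v'}$ for $\lambda$-a.e. $v'$. For fixed $v$, apply this to the countably many points of $\bar H_v\setminus H(\lambda)$. We obtain
\begin{equation}\label{eq:disjoint}
\bar H_v\cap\bar H_{v'}\subset H(\lambda)\qquad\text{for }\lambda\otimes\lambda\text{-a.e. }(v,v').
\end{equation}
Set $\bar H_\dagger=\emptyset$. By \eqref{eq:disjoint}, for $\hat\lambda^{\otimes m}$-a.e. $(v_1,\dots,v_m)$ the sets $\bar H_{v_l}\setminus H(\lambda)$ are pairwise disjoint. For these tuples, \eqref{eq:field} shows that the $Y_{v_l}$ are conditionally independent given $\Gc_{H(\lambda)}$. Let $g_1,\dots,g_m$ be bounded Borel functions, and let $\zeta$ be bounded and $\Gc_{H(\lambda)}$-measurable. By Fubini's theorem,
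\begin{align*}
\E\Big[\zeta\prod_lg_l(Y_{V_l})\Big]
&=\int\hat\lambda^{\otimes m}(dv)\,\E\Big[\zeta\prod_l\E[g_l(Y_{v_l})|\Gc_{H(\lambda)}]\Big]\\
&=\E\Big[\zeta\prod_l\langle g_l,\hat M^\lambda[Y]\rangle\Big].\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:wp}]
We first check that \eqref{eq:field} passes to limits. Suppose that $Y^k$ has such a representation and that $Y^k_u\to Y_u$ in $L^2(\Omega;\Cc^d)$ for each $u$. The function
\[
u\longmapsto\E\|Y^k_u-Y_u\|_T^2=\lim_l\E\|Y^k_u-Y^l_u\|_T^2
\]
is Borel. Let $k_j(u)$ be the first $k$ for which it is at most $4^{-j}$. Then $k_j$ is Borel and $Y_u^{k_j(u)}\to Y_u$ a.s., which gives \eqref{eq:field} for $Y$.

For a field $Y$, set
\[
\Phi(Y)_u(t)=\phi_0(\theta(u),U_u)+\int_0^t\phi\big(\theta(u),Y_u(s),M_s^{K(u,\cdot)}[Y]\big)\,d\Bb_u(s).
\]
By Lemma \ref{lem:agg} (i) and \eqref{eq:growth}, the integrand is continuous and adapted, and its supremum is bounded in $L^2$ uniformly in $u$. The Riemann sums have the form \eqref{eq:field} and converge in $L^2(\Omega;\Cc^d)$. Hence $\Phi(Y)$ is a field.

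Let $\Delta_t(Y,Y')=\sup_u\E\|Y_u-Y'_u\|_t^2$. The Burkholder--Davis--Gundy (BDG) inequality and Lemma \ref{lem:agg} (ii) give
\[
\Delta_t(\Phi(Y),\Phi(Y'))\le C\int_0^t\Delta_s(Y,Y')\,ds.
\]
This proves uniqueness, and it shows that the Picard iterates started at zero converge to a field solving \eqref{eq:limit}. By \eqref{eq:growth} and the BDG and Jensen inequalities,
\[
\sup_u\E\|\Phi(Y)_u\|_t^6\le C+C\int_0^t\sup_u\E\|Y_u\|_s^6\,ds .
\]
The sixth moments of the iterates are thus bounded, and Fatou's lemma gives the first estimate in \eqref{eq:mom}. The second follows from BDG.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Fix $V_1=u$, and write
\[
M_t=M_t^{K(u,\cdot)}[X],\qquad M^m_t=\frac1m\sum_{j\le m,\ V_{1j}\ne\dagger}\delta_{X_{V_{1j}}(t)}.
\]

\textbf{Part 1: Sampling error.}
By Lemma \ref{lem:agg} (iii), given $\Gc_{H_u}$, the measure $\hat M^m_t$ is the empirical measure of $m$ independent samples from $\hat M_t$. Lemma \ref{lem:fg} and \eqref{eq:mom} yield
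\begin{equation}\label{eq:sampling}
\E D^2(M^m_t,M_t)\le Cm^{-2/(d+4)}.
\end{equation}
Let $\eta_t=|\phi(\theta(u),X_u(t),M^m_t)-\phi(\theta(u),X_u(t),M_t)|$. Define $\varepsilon_m$ as the supremum of $\E\eta_t^2$ over all networks, $u$ and $t$. In the Lipschitz case, \eqref{eq:sampling} gives the stated rate.

In general, let $\omega_R$ be the modulus of continuity of $\phi$ on the compact set
\[
\Theta\times\{|x|\le R\}\times\{\mu:\langle|\cdot|^6,\mu\rangle\le R\}.
\]
By \eqref{eq:mom}, both arguments of $\phi$ in $\eta_t$ lie in this set with probability at least $1-C/R$. Also $\E\eta_t^4\le C$ by \eqref{eq:growth}. The Cauchy--Schwarz and Markov inequalities give, for $\delta>0$,
\[
\varepsilon_m\le\omega_R(\delta)^2+C\big(R^{-1}+\delta^{-2}m^{-2/(d+4)}\big)^{1/2}.
\]
Letting $m\to\infty$, then $\delta\to0$, then $R\to\infty$ shows that $\varepsilon_m\to0$.

\textbf{Part 2: Iteration.}
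Let $e_r(t)=\sup_u\E[\|Y^r_1-X_{V_1}\|_t^2\,|\,V_1=u]$, so that $e_0\le C$. For $\alpha=1$, the measure in \eqref{eq:tree} has the same mass as $M^m_t$. Their squared $\Wc_2$-distance is at most
\[
\frac1m\sum_{j\le m,\ V_{1j}\ne\dagger}|Y^r_{1j}(t)-X_{V_{1j}}(t)|^2 .
\]
By the branching property, this sum has expectation at most $e_r(t)$. Apply the BDG and Gr\"onwall inequalities with $V$ fixed, and then average over $V$. This gives
\[
e_{r+1}(t)\le C\varepsilon_m+C\int_0^te_r(s)\,ds .
\]
By induction, $e_r(T)\le Ce^{CT}\varepsilon_m+C(CT)^r/r!$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cont}]
We follow the scheme of \cite{BHK}.

\textbf{Part 1: Tightness.}
By \eqref{eq:mom} and Kolmogorov's criterion, the mean measures $\E\mu^{\Nb}=\int\nu(du)\Lc(X_u)$ form a tight family as $\Nb$ ranges over all networks. The laws of $\mu^{\Nb}$ are then tight for the weak topology \cite[Chapter I, (2.5)]{Szn}. Since $\E\langle\|\cdot\|_T^6,\mu^{\Nb}\rangle\le C$, they are also tight in $\Pc_2(\Cc^d)$.

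\textbf{Part 2: Joint moments.}
Let $g,g_1,\dots,g_q$ be bounded Lipschitz functions on path space. Lemma \ref{lem:agg} (iii), with $\lambda=\nu$, gives
\[
J(\Nb):=\E\Big[g(W)\prod_{l\le q}\langle g_l,\mu^{\Nb}\rangle\Big]=\E\Big[g(W)\prod_{l\le q}g_l(X_{V_l})\Big].
\]
Let $J_{m,r}(\Nb)$ be the last expectation with $Y^r_l$ in place of $X_{V_l}$. By Theorem \ref{thm:rate}, $J_{m,r}\to J$ uniformly over networks as $m,r\to\infty$.

Given $V$, the law of $(W,Y^r_1,\dots,Y^r_q)$ depends only on the sample restricted to a finite forest. Indeed, the sample specifies the living words, their marks, and which of them share a noise. For a fixed set of living words and a fixed relation $\sim$, the system \eqref{eq:tree} is Lipschitz in the state and continuous in the marks. By Gr\"onwall's inequality and dominated convergence, its solution depends continuously in $L^2$ on the marks. Hence $J_{m,r}(\Nb)$ is the expectation of a fixed continuous function on $\Sigma$, evaluated at the sample.

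Lemma \ref{lem:sample} gives $J_{m,r}(\Nb_n)\to J_{m,r}(\Nb)$, and therefore $J(\Nb_n)\to J(\Nb)$. The bounded continuous functions $(w,\mu)\mapsto g(w)\prod_l\langle g_l,\mu\rangle$ are closed under products and generate the Borel $\sigma$-field. They thus determine probability measures. Together with Part 1, this proves \eqref{eq:conv}.

\textbf{Part 3: The case $H(\nu)=\emptyset$.}
Now $\mu^{\Nb}=\Gamma(W)$ for a Borel map $\Gamma$. By Lusin's theorem, $\Gamma$ is continuous on a compact set $E$ with $\P(W\notin E)\le\varepsilon$. The set $\{(w,\mu):w\in E,\ \Wc_2(\mu,\Gamma(w))\ge\delta\}$ is closed and has probability zero in the limit. Hence
\[
\limsup_n\P\big(\Wc_2(\mu^{\Nb_n},\mu^{\Nb})\ge\delta\big)\le\varepsilon .
\]
This proves convergence in probability. The squared distances are uniformly integrable by \eqref{eq:mom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
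Assume (i). By Theorem \ref{thm:compact}, a subsequence converges to a network $\Nb$, and by (i) so does the whole sequence. Proposition \ref{prop:cont} gives (ii), which implies (iii).

By Proposition \ref{prop:test} below, each function $\Nb\mapsto t(F,\Nb)$ is a uniform limit of functions $\E[\Lambda(\mu^{\Nb})]$, with $\Lambda$ bounded and continuous and with elementary coefficients. Hence (iii) implies (i). For the same reason, a network $\Nb$ as in (ii) satisfies $t(F,\Nb_n)\to t(F,\Nb)$. The last assertion is Theorem \ref{thm:compact} (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lln}]
Let $a_k(\Nb)=\sum_{a\in S}\nu K^k(\{a\})^2$. This is the density of the pattern made of two paths with $k$ edges whose ends are identified. Condition \eqref{eq:wise} is equivalent to $a_k(\Nb_n)\to0$ for all $k$.

Assume \eqref{eq:wise}. Every subsequence has a further subsequence converging to some $\Nb$. Then $a_k(\Nb)=0$ for all $k$, which means $H(\nu)=\emptyset$. By Proposition \ref{prop:cont}, $\E\,\Wc_2^2(\mu^{\Nb_n},\mu^{\Nb})\to0$ along this subsequence. Since $\mu^{\Nb}$ is $W$-measurable, convexity gives
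\[
\Wc_2^2\big(\E[\mu^{\Nb_n}|W],\mu^{\Nb}\big)\le\E\big[\Wc_2^2(\mu^{\Nb_n},\mu^{\Nb})\,\big|\,W\big].
\]
The triangle inequality proves \eqref{eq:lln}.

For the converse, apply Lemma \ref{lem:ode} below to a path with $k$ edges. Take $g_\alpha=1$, except at the last word, where $g_\alpha(\theta,z)=\chi(z):=\operatorname{sign}(z-\frac12)$. We obtain admissible coefficients and a bounded Lipschitz function $O$ such that
\[
\langle O,\mu^{\Nb_n}\rangle=\sum_j\big(\nu^n(\xi^n)^k\big)_j\,\chi(U_j).
\]
This variable is centered, is independent of $W$, and has variance $a_k(\Nb_n)$. Thus \eqref{eq:lln} forces $a_k(\Nb_n)\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:regimes}]
(i) All words are alive. In the network defining $\mu^*$, distinct words a.s. occupy distinct points. By Proposition \ref{prop:cont} and Theorem \ref{thm:main}, the stated convergence is therefore equivalent to $\P(V^n_\alpha=V^n_\beta)\to0$ for all $\alpha\ne\beta$.

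The number $c^n_k$ is this probability for two siblings whose parent has $k+1$ letters, so \eqref{eq:mv} is necessary. Conversely, given $\alpha\ne\beta$, we may assume that $\alpha$ is not an ancestor of $\beta$. Condition on the walk outside the subtree of $\alpha$. If $\alpha$ is a root, the probability is $1/n$. If $\alpha$ has a parent $\alpha'$ with $k+1$ letters, it is at most $\E\max_j\xi^n_{V_{\alpha'},j}\le(c^n_k)^{1/2}$.

(ii) Here $\sum_j(\xi^n_{ij})^2=1/\deg(i)$. The case $k=0$ gives necessity. The measure $\deg(\cdot)/n$ dominates $\nu^n$ and is invariant under $\xi^n$. Hence $(\nu^n(\xi^n)^k)_i\le\deg(i)/n$, and for every $R>0$,
\[
c^n_k\le\frac1R+\frac1n\#\{i:\deg(i)\le R\}.
\]
This gives sufficiency.

(iii) Suppose that $G_n$ converges locally weakly to $(G,o)$. The law of the sample on a finite subtree with one root is determined by a ball around that root, so it converges. The size of a ball of fixed radius around a uniform vertex is tight. Hence the distance between two independent uniform vertices diverges, and coincidences between different trees have vanishing probability. The whole sample thus converges in law.

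In the limit, the walk from one root a.s. traverses every edge of $G$. So $(G,o)$ is recovered from the sample by identifying equivalent words and merging parallel edges. Distinct local weak limit points therefore give distinct limit laws of the sample, which proves the converse.

(iv) The conditioning used in (i) gives $\P(\alpha\sim\beta)\le1/n$ for $\alpha\ne\beta$. Thus patterns with a block of more than one word have vanishing density. By \eqref{eq:hom}, the other densities are constant multiples of products of tree densities of $G^n$.
\end{proof}

\section{Characterization of network limits}\label{app:limits}

\begin{proof}[Proof of Theorem \ref{thm:compact} (ii)]
Fix $\Nb$ and $m\ge1$. We generate points $P_l\in S\cup\{\dagger\}$, indexed by the nonempty words $l$ over $[m]$ with at most $m+1$ letters. The words are treated one at a time, parents before children. For a one-letter word, draw a new point from $\nu$. For a word $lj$, check whether some word $l'j$ with $P_{l'}=P_l$ has already been treated. If so, set $P_{lj}=P_{l'j}$. Otherwise, draw a new point from $\hat K(P_l,\cdot)$.

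The joint law does not depend on the order of treatment. Indeed, two permitted orders differ by swaps of consecutive words, neither of which is the parent of the other. Consider two such words, given all earlier values. If they have the same last letter and the same parent value, they receive one common value. Otherwise each is copied or drawn independently. In both cases their order is irrelevant.

Define a random finite network $\Nb^m$ on the points $P_l\ne\dagger$, with the inherited marks and the weights $\frac1m\sum_{j\le m}\delta_{P_j}$. If $l$ has at most $m$ letters, the row of $P_l$ is the restriction to $S$ of $\frac1m\sum_{j\le m}\delta_{P_{lj}}$. The copying rule makes this well defined. All other rows are zero.

Let $F$ be a pattern with $|\ff|\le m$. To generate the branching walk of $\Nb^m$ on $\ff$, choose independent uniform letters $J_\alpha\in[m]$. Put $V_\alpha=P_{l(\alpha)}$, where $l(\alpha)$ lists these letters along the ancestral line of $\alpha$. With probability at least $1-|\ff|^2/m$, the letters are distinct. In that case, treat the words $l(\alpha)$ first. No copying occurs among them, so $(V_\alpha)_{\alpha\in\ff}$ has the law of the branching walk of $\Nb$.

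It follows that $\E\,t(F,\Nb^m)\to t(F,\Nb)$. The density of two disjoint copies of $F$ is $t(F,\cdot)^2$, so the convergence holds in $L^2$. As in Lemma \ref{lem:sample}, the sample law of $\Nb^m$ then converges in probability to that of $\Nb$. A realization of an almost surely convergent subsequence gives the required networks.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact} (i)]
Weak convergence of laws on $\Sigma$ is metrizable. By (ii) and Lemma \ref{lem:sample}, we may therefore assume that all $\Nb_n$ are finite. Let $V^n$ be their branching walks.

\textbf{Part 1: Labels.}
Choose $w_{\alpha\beta}>0$ with $\sum_{\alpha,\beta\in\T}w_{\alpha\beta}=1$. Given labels $\ell_n(i)\in\{0,1\}^\N$ of the vertices, let $q_n(\alpha,\beta,k)$ be the probability that $V^n_\alpha,V^n_\beta$ are distinct vertices whose labels agree in the first $k$ digits. For independent uniform labels, its mean is at most $2^{-k}$. The mean of $\sum_{\alpha,\beta}\sum_{k\ge1}w_{\alpha\beta}2^{k/2}q_n(\alpha,\beta,k)$ is then less than $3$. We can thus fix deterministic labels such that
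\begin{equation}\label{eq:labels}
q_n(\alpha,\beta,k)\le3\,w_{\alpha\beta}^{-1}\,2^{-k/2}\qquad\text{for all }n,\alpha,\beta,k.
\end{equation}

\textbf{Part 2: A universal kernel.}
For a compact metrizable space $E$, let $\mathcal S(E)$ be the compact metrizable space of subprobability measures on $E$. Define
\[
S_0=\Theta\times\{0,1\}^\N,\qquad S_{r+1}=S_0\times\mathcal S(S_r).
\]
Define $p_r:S_{r+1}\to S_r$ by $p_0(a,\kappa)=a$ and $p_r(a,\kappa)=(a,(p_{r-1})_\#\kappa)$. Let $S$ be the inverse limit, which is compact and metrizable.

A point $x\in S$ has coordinates $x_{r+1}=(x_0,\kappa_r)$, where the measures $\kappa_r\in\mathcal S(S_r)$ are consistent under the projections. By Kolmogorov's extension theorem, they are the marginals of a unique measure $K(x,\cdot)\in\mathcal S(S)$. The map $x\mapsto K(x,\cdot)$ is continuous, because continuous functions of a single coordinate are dense in $C(S)$. The coordinate $x_0$ defines a mark $\theta(x)$ and a label.

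For a vertex $i$ of $\Nb_n$, set
\[
\tau_{n,0}(i)=(\theta^n(i),\ell_n(i)),\qquad\tau_{n,r+1}(i)=\Big(\tau_{n,0}(i),\sum_j\xi^n_{ij}\delta_{\tau_{n,r}(j)}\Big).
\]
By induction, $p_r\circ\tau_{n,r+1}=\tau_{n,r}$. These coordinates thus define a point $\tau_n(i)\in S$, and $K(\tau_n(i),\cdot)=\sum_j\xi^n_{ij}\delta_{\tau_n(j)}$. With $\tau_n(\dagger)=\dagger$, the family $(\tau_n(V^n_\alpha))_\alpha$ is the branching walk with kernel $K$ and root law $(\tau_n)_\#\nu^n$.

\textbf{Part 3: Passage to the limit.}
Let $\sim_n$ be the coincidence relation of $V^n$. By compactness, along a subsequence,
\[
\big((\tau_n(V^n_\alpha))_\alpha,\sim_n\big)\longrightarrow\big((V_\alpha)_\alpha,\approx\big)
\]
in law in $(S\cup\{\dagger\})^\T\times\{0,1\}^{\T\times\T}$. Let $\nu$ be the law of $V_1$.

For the branching walk on a finite forest, the expectation of a product of continuous functions can be computed from the leaves upward. Since $K$ is continuous, the result is a product of integrals of continuous functions against the root law. Hence $V$ is the branching walk of $\Nb=(S,\nu,K,\theta)$.

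It remains to identify $\approx$. The event that $\alpha\approx\beta$ implies $V_\alpha=V_\beta\ne\dagger$ is closed, so it has probability one. Now consider the event that $\alpha\not\approx\beta$, both words are alive, and their labels agree in the first $k$ digits. It is open and closed, so its probability obeys the bound in \eqref{eq:labels}. Letting $k\to\infty$ shows that inequivalent living words a.s. occupy distinct points. Thus $\approx$ is the coincidence relation of $V$. Lemma \ref{lem:sample} gives $\Nb_n\to\Nb$ along the subsequence.
\end{proof}

\section{Linear interactions}

This appendix treats drifts that are linear in the measure. We first show that they suffice to compute all pattern densities.

Let $\ff$ be a forest. For $\alpha\in\ff$, let $g_\alpha:\Theta\times[0,1]\to\R$ be bounded, Borel, and continuous in its first argument. On a finite network, define from the leaves upward
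\[
y_\alpha(i)=g_\alpha(\theta(i),U_i)\prod_{\beta\in\ff\text{ child of }\alpha}\ \sum_j\xi_{ij}\,y_\beta(j).
\]

\begin{lem}\label{lem:ode}
There are admissible coefficients with $\phi_0$ bounded, $\phi_b=\phi_w=0$ and $\phi_p=\langle b,\mu\rangle$, $b\in C_c^\infty$, and bounded Lipschitz functions $O_\rho$ on path space, such that
\[
\langle O_\rho,\mu^{\Nb}\rangle=\sum_i\nu_i\,y_\rho(i)
\]
for every root $\rho\in\ff$ and every finite network $\Nb$.
\end{lem}

\begin{proof}
Use the state $x=(a_\alpha,z_\alpha)_{\alpha\in\ff}$ and the polynomials $Q_\alpha(x)=a_\alpha\prod_\beta z_\beta$, where $\beta$ ranges over the children of $\alpha$ in $\ff$. Start particle $i$ at $a_{i,\alpha}=g_\alpha(\theta(i),U_i)$ and $z_{i,\alpha}=0$, and let
\[
\dot a_{i,\alpha}=0,\qquad\dot z_{i,\alpha}=\sum_j\xi_{ij}\,Q_\alpha(X_j).
\]
Let $n_\alpha$ be the number of words in the subtree of $\ff$ rooted at $\alpha$. Induction from the leaves gives
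\[
Q_\alpha(X_i(t))=\gamma_\alpha\,t^{n_\alpha-1}y_\alpha(i),\qquad\gamma_\alpha=\prod_\beta\frac{\gamma_\beta}{n_\beta}>0 .
\]
Since the row sums are at most one, the solution stays in a ball that does not depend on the network. Multiply each $Q_\alpha$ by a smooth compactly supported function equal to one on this ball. The solution is unchanged, and $O_\rho(x)=Q_\rho(x(T))/(\gamma_\rho T^{n_\rho-1})$ has the required property.
\end{proof}

\begin{prop}\label{prop:test}
For every pattern $F$ and every $\delta>0$, there are elementary coefficients and a bounded continuous function $\Lambda$ on $\Pc_2(\Cc^d)$ such that $|t(F,\Nb)-\E\Lambda(\mu^{\Nb})|\le\delta$ for all networks $\Nb$.
\end{prop}

\begin{proof}
Assign a different Rademacher function $\chi_e$ on $[0,1]$ to each pair $e=\{\alpha,\beta\}$ of distinct words in the same block of $\Pi$. Put $g_\alpha(\theta,z)=f_\alpha(\theta)\prod_{e\ni\alpha}\chi_e(z)$. The variables $\chi_e(U_i)$ are independent symmetric signs. For any map $v:\ff\to[n]$, we thus have
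\[
\E\prod_{e=\{\alpha,\beta\}}\chi_e(U_{v(\alpha)})\chi_e(U_{v(\beta)})=\mathbf 1\{v\text{ is constant on each block}\}.
\]
Take the coefficients of Lemma \ref{lem:ode}, expand the sums defining $y_\rho$, and compare with \eqref{eq:hom}. For finite networks this gives
\begin{equation}\label{eq:recover}
\E\prod_{\text{roots }\rho\in\ff}\langle O_\rho,\mu^{\Nb}\rangle=t(F,\Nb).
\end{equation}
By Theorem \ref{thm:compact} (ii) and Proposition \ref{prop:cont}, identity \eqref{eq:recover} extends to all networks.

Now replace $\phi_b=0$ by $\varepsilon I$, and call the solution $X^\varepsilon$. Lemma \ref{lem:agg} (ii) and Gr\"onwall's inequality give $\sup_u\E\|X^\varepsilon_u-X_u\|_T^2\le C\varepsilon^2$. The left-hand side of \eqref{eq:recover} therefore changes by at most $C\varepsilon$. The field $X^\varepsilon/\varepsilon$ solves the system with the elementary coefficients $\phi_0/\varepsilon$ and $b(\varepsilon\,\cdot)/\varepsilon$. It suffices to take $\varepsilon$ small and $\Lambda(\mu)=\prod_\rho\langle O_\rho(\varepsilon\,\cdot),\mu\rangle$.
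\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:borel}]
The weak solutions exist and are unique in law by Girsanov's theorem. Let $c=\|b\|_\infty$. The functions $b_k$ are Lipschitz, are bounded by $c$, and converge to $b$ almost everywhere. On one of the finite networks, let $P$ and $Q$ be the laws of the systems with $b$ and $b_k$. For a set $A$ of vertices, let $R_A(t)$ be the relative entropy of $P$ with respect to $Q$ on $\mathcal F^A_t=\sigma(X_i(s):i\in A,\ s\le t)$.

\textbf{Part 1: Mollification error.}
Fix $i\ne j$. Remove the drifts of these two particles by Girsanov's theorem, and apply the Cauchy--Schwarz inequality. With independent Brownian motions $B,B'$, independent of the initial values, we get
\[
\E_P|b-b_k|^2(X_i(t),X_j(t))\le C\Big(\E|b-b_k|^4\big(X_i(0)+B(t),X_j(0)+B'(t)\big)\Big)^{1/2}.
\]
Let $\delta_k(t)$ be the supremum of the right-hand side over the two marks. It is bounded and does not depend on the network. For fixed $t>0$, the Gaussian densities with centers in a given ball are dominated by one integrable function. The initial laws are tight, uniformly in the marks. Hence $\delta_k(t)\to0$, and $\int_0^T\delta_k(t)dt\to0$.

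\textbf{Part 2: Entropy estimate.}
This step adapts \cite{Lac,LYZ}. In the filtration $\mathcal F^A$, the drift of $X_i$, $i\in A$, is the conditional expectation of its full drift. These drifts are bounded and the initial laws agree. Girsanov's formula gives $R_A(0)=0$ and, for a.e. $t$,
\[
R_A'(t)=\frac12\sum_{i\in A}\E_P\Big|\sum_j\xi_{ij}\Big(\E_P[b(X_i,X_j)|\mathcal F^A_t]-\E_Q[b_k(X_i,X_j)|\mathcal F^A_t]\Big)\Big|^2,
\]
where the states are evaluated at time $t$. Add and subtract $\E_P[b_k(X_i,X_j)|\mathcal F^A_t]$. The two conditional expectations of $b_k$ agree when $j\in A$. When $j\notin A$, Pinsker's inequality and the chain rule for entropy bound the mean square of their difference by $2c^2(R_{A\cup\{j\}}-R_A)$. Since $\sum_j\xi_{ij}\le1$ and $\xi_{ii}=0$, we obtain
\[
R_A'\le|A|\,\delta_k+(\mathcal AR)_A,\qquad(\mathcal AR)_A:=2c^2\sum_{i\in A,\ j\notin A}\xi_{ij}\big(R_{A\cup\{j\}}-R_A\big).
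\]
The operator $\mathcal A$ generates a Markov chain on the subsets of vertices, so $e^{t\mathcal A}$ preserves positivity. The function $N_A=|A|$ satisfies $\mathcal AN\le2c^2N$, hence $e^{t\mathcal A}N\le e^{2c^2t}N$. Differentiating $e^{(T-t)\mathcal A}R(t)$ and integrating over $[0,T]$ yields
\begin{equation}\label{eq:entropy}
R_A(T)\le|A|\,e^{2c^2T}\int_0^T\delta_k(t)\,dt .
\end{equation}

\textbf{Part 3: Conclusion.}
Let $g_1,\dots,g_q$ be bounded and Lipschitz. The moment $\E\prod_{l\le q}\langle g_l,\sum_i\nu^n_i\delta_{X_i}\rangle$ is an average of expectations that involve at most $q$ particles. By \eqref{eq:entropy} and Pinsker's inequality, its values for $b$ and $b_k$ differ by a quantity that tends to zero as $k\to\infty$, uniformly in $n$. For each $k$, Proposition \ref{prop:cont} gives its limit as $n\to\infty$. Both iterated limits therefore exist and agree. The drifts are uniformly bounded, so Part 1 of the proof of Proposition \ref{prop:cont} gives tightness of all the laws involved. These moments determine the limit, which proves both assertions.
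\end{proof}

\end{document}
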